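\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definitionletter}[theoremletter]{Definition}
\newtheorem{exampleletter}[theoremletter]{Example}

\newcommand{\Sd}{\operatorname{Sd}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{The principal factor of a hyperbolic locally compact group and unique prime factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be a hyperbolic locally compact group without a cocompact amenable subgroup. We prove that $L(G)$ has a canonical direct summand that is a full nonamenable factor, and we compute its type from the modular function. It follows that a hyperbolic group without nontrivial compact normal subgroups has an amenable von Neumann algebra exactly when it has a cocompact amenable subgroup. The construction extends to groups with rank one isometries of CAT(0) spaces, including complete Kac--Moody groups with irreducible, non-spherical and non-affine Weyl group. As an application, we obtain unique prime factorization for products of hyperbolic groups with no assumption on their von Neumann algebras.
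\end{abstract}

\section{Introduction}

Ozawa showed in \cite{Oz04} that the von Neumann algebra of a countable hyperbolic group is solid, and Ozawa and Popa \cite{OP04} then proved the first unique prime factorization theorems. Both results have versions for locally compact second countable (lcsc) groups in Ozawa's class $\mathcal S$. For such a group $G$, the algebra $L(G)$ is solid \cite{BDV18}. Using the work of Houdayer and Isono \cite{HI17}, Deprez \cite{De19} proved that $L(G_1\times\dots\times G_n)$ determines $n$ and the stable isomorphism classes of the $L(G_i)$, among products of groups in class $\mathcal S$ \emph{whose von Neumann algebras are nonamenable factors}.

This last hypothesis is hard to meet, even for hyperbolic groups, which are the main source of groups in class $\mathcal S$. (A locally compact group is \emph{hyperbolic} if it has a compact generating set with a Gromov hyperbolic word metric.) Connected groups have amenable von Neumann algebras \cite{Co76}, and discrete series representations often obstruct factoriality. Factors have been found for particular families by Suzuki \cite{Su17} and Morando \cite{Mo25}, and in the Hecke algebras of right-angled buildings by Garncarek \cite{Ga16} and Raum and Skalski \cite{RS23}. Type III examples acting on trees were proposed by Raum \cite{Ra19}; the introduction of \cite{De19} records a gap in the original argument.

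Nonamenability itself has been settled for groups acting on trees. Houdayer and Raum \cite{HR19} proved it for minimal actions that are not locally $2$-transitive. Recently, Houdayer and Morando \cite[Theorem~B]{HM26} showed that a closed nonamenable group acting minimally on a locally finite tree has amenable von Neumann algebra if and only if it is $2$-transitive on the boundary. For general hyperbolic groups, the closest result that we know is due to Caprace, Kalantar and Monod \cite[Theorem~B]{CKM23}: if $G$ has a uniform lattice and no cocompact amenable subgroup, then $G$ is not of type~I.

In this paper, we show that every hyperbolic group without a cocompact amenable subgroup gives rise to a nonamenable factor. The factor is singled out by a positivity condition.

\begin{definitionletter}\label{def}
Let $G$ be a lcsc group. A minimal central projection $z\in L(G)$ is called \emph{principal} if $zL^2(G)$ contains a nonzero nonnegative function. We then call $M(G)=zL(G)$ the \emph{principal factor} of $G$.
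\end{definitionletter}

There is at most one principal projection (Lemma~\ref{positive}). If $L(G)$ is a factor, then $M(G)=L(G)$. For a compact group, the principal projection corresponds to the trivial representation, while $\mathrm{SL}_2(\mathbb R)$ has none. We write $\delta_G$ for the modular function and $\Sd$ for the point spectrum invariant of Connes \cite{Co74}.

\begin{theoremletter}\label{hyperbolic}
Let $G$ be a hyperbolic lcsc group without a cocompact amenable subgroup. Then $G$ has a principal factor. This factor is nonamenable, full and solid, and
\[\Sd(M(G))=\delta_G(G).\]
It is of type $\mathrm{II}$ if $G$ is unimodular, of type $\mathrm{III}_\lambda$ if $\delta_G(G)=\lambda^{\mathbb Z}$ with $0<\lambda<1$, and of type $\mathrm{III}_1$ if $\delta_G(G)$ is dense in $\mathbb R_{>0}$.
\end{theoremletter}

The hyperbolic groups that are excluded here are either amenable or classified in \cite{CCMT15}. This gives the following characterization.

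\begin{corollaryletter}\label{characterization}
Let $G$ be a hyperbolic lcsc group without nontrivial compact normal subgroups. Then $L(G)$ is amenable if and only if $G$ has a cocompact amenable subgroup.
\end{corollaryletter}

The ``only if'' part holds for every hyperbolic group. It extends the corresponding implication in \cite{HM26} beyond trees. It also strengthens \cite[Theorem~B]{CKM23}, since it replaces type~I by amenability of $L(G)$ and needs neither a lattice nor unimodularity.

Theorem~\ref{hyperbolic} follows from a more general result, which uses neither class $\mathcal S$ nor cocompactness. The terminology is recalled in Section~\ref{sec:rankone}.

\begin{theoremletter}\label{main}
Let $X$ be a connected, locally finite hyperbolic graph or a proper CAT(0) space. Let $G\curvearrowright X$ be a proper, non-elementary isometric action of a lcsc group, with limit set $\Lambda$. Assume that some point of $X$ has an open stabilizer, that $G$ contains a rank one isometry, and that $G$ is not transitive on ordered pairs of distinct points of $\Lambda$.

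Then $G$ has a principal factor. It is nonamenable and full, and its type and its invariant $\Sd$ are as in Theorem~\ref{hyperbolic}.
\end{theoremletter}

An open stabilizer always exists if $X$ is a graph or if $G$ is totally disconnected. Together with work of Caprace and Fujiwara \cite{CF10}, the theorem applies to buildings.

\begin{corollaryletter}\label{buildings}
Let $G$ be a closed, Weyl-transitive group of type-preserving automorphisms of a locally finite building of finite rank whose type is irreducible, non-spherical and non-affine. Then $M(G)$ exists and is a full nonamenable factor of type $\mathrm{II}$. This applies to all complete Kac--Moody groups over finite fields with such a Weyl group.
\end{corollaryletter}

For hyperbolic groups, we can now remove the hypothesis on $L(G_i)$ from the factorization theorem of \cite{De19}.

\begin{theoremletter}\label{upf}
Let $G_1,\dots,G_n$ and $H_1,\dots,H_m$ be hyperbolic lcsc groups, none of which has a cocompact amenable subgroup. Suppose that $L(G_1\times\dots\times G_n)$ and $L(H_1\times\dots\times H_m)$ are stably isomorphic. Then $n=m$ and, after relabeling, for every $i$,
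\begin{enumerate}
\item[(i)] $M(G_i)$ is stably isomorphic to a direct summand of $L(H_i)$,
\item[(ii)] $\delta_{G_i}(G_i)=\delta_{H_i}(H_i)$.
\end{enumerate}
\end{theoremletter}

\begin{exampleletter}
A nonamenable hyperbolic group with a cocompact amenable subgroup is unimodular, by the classification in \cite[Theorem~D]{CCMT15}. So every nonamenable, non-unimodular hyperbolic group has a full, solid principal factor of type III. For integers $2\le k<l$, let $G(k,l)$ be the closure of the Baumslag--Solitar group $\mathrm{BS}(k,l)$ in the automorphism group of its Bass--Serre tree. It is nonamenable and its modular function has image $(k/l)^{\mathbb Z}$. Thus $M(G(k,l))$ is of type $\mathrm{III}_{k/l}$, and the von Neumann algebra of a finite product of such groups determines the ratios $k/l$, with multiplicities.
\end{exampleletter}

To prove Theorem~\ref{main}, we take two rank one elements whose axes are inequivalent in the sense of Bestvina and Fujiwara \cite{BF09}. Their words give exponentially many double cosets of a compact open subgroup. The associated Hecke operators are not unitary, but an inequality in the style of Haagerup \cite{Ha79} bounds their norms linearly. This suffices to run the ping-pong argument of Powers \cite{Po75}, and produces an operator in $C^*(L(G),L(G)')$ whose essential norm is smaller than its norm. Its Perron--Frobenius eigenvector spans the principal summand as a bimodule. The use of compact operators in this C*-algebra to detect fullness goes back to \cite{AO75,Co76}, and the geometric alternative in Proposition~\ref{letters} follows ideas of \cite{CF10,Ha09}. For discrete groups, ping-pong arguments of this kind are developed in \cite{DGO17}.

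We do not describe the complement of the principal factor, so we do not decide when $L(G)$ itself is a factor. We also do not prove that the factors in Corollary~\ref{buildings} are prime when $G$ is not hyperbolic.

\section{Preliminaries and notation}

All locally compact groups are second countable, all actions are continuous, and we integrate with respect to a left Haar measure $\mu$.

\subsection{Group von Neumann algebras}

The algebra $L(G)$ is in standard form on $L^2(G)$, with
\[(\lambda_g\xi)(t)=\xi(g^{-1}t),\qquad (J\xi)(t)=\delta_G(t)^{-1/2}\overline{\xi(t^{-1})}.\]
We put $\rho_g=J\lambda_gJ$, so that $(\rho_g\xi)(t)=\delta_G(g)^{1/2}\xi(tg)$. For a Borel set $E\subseteq G$, we denote by $P_E$ the operator of multiplication by $1_E$.

\begin{lemma}\label{positive}
Let $z,z'\in L(G)$ be central projections whose ranges contain nonzero nonnegative functions $\xi$ and $\eta$. Then $zz'\ne0$.
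\end{lemma}
\begin{proof}
By Tonelli's theorem, $\int_G\langle\lambda_g\xi,\eta\rangle\,dg>0$. So $\lambda_g\xi\in zL^2(G)$ is not orthogonal to $\eta$ for some $g$.
\end{proof}

Suppose that $G$ has a compact open subgroup $K$. Then $G_0=\ker\delta_G$ contains $K$ and is open. We view $L^2(G_0)\subseteq L^2(G)$ and $L(G_0)\subseteq L(G)$. The modular operator of the Plancherel weight is multiplication by $\delta_G$. Hence this weight is almost periodic and its centralizer is $L(G_0)$. We write
\[p=\frac1{\mu(K)}\int_K\lambda_k\,dk,\qquad \Pi=pJpJ,\qquad \deg(g)=|KgK/K|=[K:K\cap gKg^{-1}].\]
The projections $p$ and $\Pi$ map onto the left $K$-invariant and the bi-$K$-invariant functions, respectively. We have $\deg(gh)\le\deg(g)\deg(h)$ for all $g,h\in G$, and $\deg(g^{-1})=\deg(g)$ for $g\in G_0$.

A factor is \emph{full} if all its bounded centralizing sequences are trivial. We use the following well-known criterion.

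\begin{lemma}\label{full}
Let $M$ be a factor with separable predual, in standard form. If $C^*(M,JMJ)$ contains a nonzero compact operator, then it contains all compact operators and $M$ is full.
\end{lemma}
\begin{proof}
The first claim holds because $C^*(M,JMJ)$ is irreducible. A bounded centralizing sequence $(v_n)$ asymptotically commutes, in the strong topology, with every element of this C*-algebra. Apply this to the projection onto a separating unit vector $\zeta$ to get $v_n\zeta-\langle v_n\zeta,\zeta\rangle\zeta\to0$.
\end{proof}

The invariant $\Sd(M)$ is the intersection of the point spectra of all almost periodic weights on $M$. If $M$ is full and $\varphi$ is an almost periodic weight whose centralizer is a factor, then $\Sd(M)$ is the point spectrum of $\Delta_\varphi$ and $S(M)$ is its spectrum; see \cite[Section~4]{Co74} and \cite[Section~3.2]{Co73}.

\subsection{Rank one isometries}\label{sec:rankone}

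Let $X$ be a connected, locally finite hyperbolic graph or a proper CAT(0) space, with Gromov or visual boundary $\partial X$. In the first case, an isometry has \emph{rank one} if it is loxodromic. In the second case, it has \emph{rank one} if it has an axis that does not bound a flat half-plane. A rank one isometry $g$ has exactly two fixed points $g^\pm\in\partial X$, and $g^{\pm n}x\to g^\pm$ for all $x\in X$. An action is \emph{non-elementary} if its limit set has at least three points and it fixes no point of $\partial X$.

We write $(x|x')_y=\frac12\big(d(x,y)+d(x',y)-d(x,x')\big)$. For a geodesic $\gamma:[0,\ell]\to X$, put $\pi_\gamma(x)=(x|\gamma(\ell))_{\gamma(0)}\in[0,\ell]$. We say that $\gamma$ is \emph{$D$-contracting} if, whenever
\[\pi_\gamma(x)+D\le t\le\pi_\gamma(x')-D,\]
every geodesic from $x$ to $x'$ passes within distance $D$ of $\gamma(t)$. This property is preserved by reversing $\gamma$ and by increasing $D$. We use two standard facts.

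\begin{enumerate}
\item[(R1)] Let $g$ have rank one and let $o\in X$. There is a $D$ such that, for all $n\ge1$, every geodesic from $o$ to $g^no$ is $D$-contracting and lies at Hausdorff distance at most $D$ from $\{o,go,\dots,g^no\}$.
\item[(R2)] Let $H$ be a non-elementary group of isometries containing a rank one element. Its limit set $\Lambda$ is perfect and is the smallest nonempty closed invariant subset of $\partial X$. The pairs $(g^-,g^+)$, with $g\in H$ of rank one, are dense in $\Lambda\times\Lambda$. The group $H$ contains a nonabelian free subgroup all of whose nontrivial elements have rank one.
\end{enumerate}

For hyperbolic spaces, see \cite[Sections~7 and~8]{Gr87}. For CAT(0) spaces, (R2) is \cite[Theorem~1.1]{Ha09}, and (R1) follows from \cite[Section~3 and Theorem~5.4]{BF09}. The latter reference uses the nearest point projection, which agrees with $\pi_\gamma$ up to a bounded error by the thin triangle property proved there.

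The next lemma is also known (see \cite{CF10,Ha09}), but we include the short proof.

\begin{lemma}\label{closed}
Let $G\curvearrowright X$ be proper and let $g\in G$ have rank one. The $G$-orbit of $(g^-,g^+)$ is closed in the space of pairs of distinct points of $\partial X$.
\end{lemma}
\begin{proof}
Suppose that $h_n(g^-,g^+)\to(\xi,\eta)$ with $\xi\ne\eta$. Fix $o\in X$ and take $D$ as in (R1) for $g$ and $g^{-1}$. After multiplying $h_n$ on the right by a power of $g$, we may assume that $h_no$ is a point of $h_n\langle g\rangle o$ closest to $o$.

Let $\gamma$ be a geodesic from $h_no$ to $h_ng^ko$, with $|k|$ large. We claim that $\pi_\gamma(o)\le4D$. Otherwise, put $t=\pi_\gamma(o)-D>3D$. A geodesic from $h_no$ to $o$ passes within $D$ of $\gamma(t)$, so $d(o,\gamma(t))\le d(o,h_no)-t+2D$. As $\gamma(t)$ is within $D$ of $h_n\langle g\rangle o$, this contradicts the choice of $h_n$.

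By the claim, every geodesic from $o$ to $h_ng^ko$ passes within $D$ of $\gamma(5D)$, and hence within $6D$ of $h_no$. Letting $k\to\pm\infty$, we get rays from $o$ to $h_ng^-$ and to $h_ng^+$ that both pass within $6D$ of $h_no$. Since $\xi\neq\eta$, the sequence $h_no$ must be bounded. By properness, $h_n$ has a limit point $h$, and $(\xi,\eta)=h(g^-,g^+)$.
\end{proof}

\section{Paths built from two rank one elements}

In this section and the next, $G\curvearrowright X$ is as in Theorem~\ref{main}. We fix a point $o\in X$ whose stabilizer $K$ is open, and hence compact open.

\begin{proposition}\label{letters}
There exist $D>0$, elements $a,b\in G_0$ and, for $s\in\{a,b\}$, geodesics $\gamma_s:[0,\ell_s]\to X$ from $o$ to $so$ with the following properties, where $\ell=\min(\ell_a,\ell_b)$.
\begin{enumerate}
\item[(i)] Both geodesics are $D$-contracting and $\ell>12D$.
\item[(ii)] $(s^{-1}o|s'o)_o\le D$ for all $s,s'\in\{a,b\}$.
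\item[(iii)] No $h\in G$ satisfies $d(h\gamma_a(t),\gamma_b(t))\le14D$ for all $t\in[6D,\ell-6D]$. The same is true for the reversed geodesics $t\mapsto\gamma_s(\ell_s-t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By (R2), some commutator in $G$ has rank one. Call it $a_0$; it lies in $G_0$. Since $G_0$ is normal, its limit set and its set of fixed points in $\partial X$ are closed and $G$-invariant. The first is nonempty and the second has at most two points. By (R2), the first equals $\Lambda$ and the second is empty. So $G_0$ is non-elementary.

By assumption and by Lemma~\ref{closed}, the orbit of $(a_0^-,a_0^+)$ has a nonempty open complement in the space of pairs of distinct points of $\Lambda$. Applying (R2) to $G_0$, we find a rank one element $b_0\in G_0$ such that
\begin{equation}\label{inequivalent}
(b_0^-,b_0^+)\notin G\cdot(a_0^-,a_0^+)\qquad\text{and}\qquad\{b_0^-,b_0^+\}\cap\{a_0^-,a_0^+\}=\emptyset.
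\end{equation}
We take $a=a_0^L$ and $b=b_0^L$ with $L$ large, and choose any geodesics $\gamma_a$ and $\gamma_b$. Let $D$ be as in (R1) for $a_0^{\pm1}$ and $b_0^{\pm1}$.

For $s=s'$, property (ii) holds because $o$ is within $D$ of a geodesic from $s^{-1}o$ to $so$. Suppose that $(a_0^{-L}o|b_0^Lo)_o$ is unbounded in $L$. By contraction of $\gamma_b$, geodesics from $o$ to $a_0^{-L}o$ then pass within $D$ of points of $\gamma_b$ arbitrarily far from $o$. Hence $d(a_0^{-i}o,b_0^jo)\le3D$ for arbitrarily large $i$ and $j$, so $a_0^-=b_0^+$. This contradicts \eqref{inequivalent}. The same argument applies with $a_0$ and $b_0$ exchanged. After increasing $D$, independently of $L$, we thus have (ii) for all $L$ and (i) for all large $L$.

Suppose that for infinitely many $L$, an element $h_L$ violates the first part of (iii). Choose $i_L$ and $j_L$ such that $a_0^{i_L}o$ is within $D$ of $\gamma_a(\ell/2)$ and $b_0^{j_L}o$ is within $D$ of $\gamma_b(\ell/2)$. The elements $b_0^{-j_L}h_La_0^{i_L}$ move $o$ by at most $16D$, so along a subsequence they converge to some $h\in G$. Along a further subsequence, the geodesics $a_0^{-i_L}\gamma_a$ and $b_0^{-j_L}\gamma_b$, centered at the parameter $\ell/2$, converge to lines from $a_0^-$ to $a_0^+$ and from $b_0^-$ to $b_0^+$. The element $h$ maps the first line pointwise within $14D$ of the second. So $ha_0^\pm=b_0^\pm$, contradicting \eqref{inequivalent}. The reversed geodesics are treated in the same way.
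\end{proof}

We fix these data and put $\bar\ell=\max(\ell_a,\ell_b)$. A \emph{word} is a finite sequence $w=s_1\cdots s_n$ of letters from $\{a,b\}$. We use the same symbol for its value in $G_0$. For $h\in G$, the \emph{path} $[h,w]$ has vertices and edges
\[y_i=hs_1\cdots s_io\quad(0\le i\le n),\qquad e_i=hs_1\cdots s_{i-1}\gamma_{s_i}\quad(1\le i\le n).\]
We say that $x\in X$ is \emph{behind} $e_i$ if $(x|y_i)_{y_{i-1}}\le5D$, and \emph{beyond} $e_i$ if $(x|y_{i-1})_{y_i}\le5D$. These two Gromov products add up to $\ell_{s_i}>12D$, so the conditions exclude each other. By contraction,
\begin{equation}\label{crossing}
\begin{gathered}
\text{if $x$ is behind $e_i$ and $x'$ is beyond $e_i$, then every geodesic from $x$ to $x'$}\\
\text{passes within $D$ of $e_i(t)$, for every $t\in[6D,\ell-6D]$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{order}
For $1\le i<n$, every $x\in X$ is beyond $e_i$ or behind $e_{i+1}$. Consequently, a point beyond an edge is beyond all earlier edges, and a point behind an edge is behind all later edges.
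\end{lemma}
\begin{proof}
Suppose that $(x|y_{i-1})_{y_i}>5D$ and $(x|y_{i+1})_{y_i}>5D$. Let $q\in e_i$ and $q'\in e_{i+1}$ be the points at distance $4D$ from $y_i$. By contraction, a geodesic from $y_i$ to $x$ passes within $D$ of both $q$ and $q'$. It does so at parameters in $[3D,5D]$, so $d(q,q')\le4D$. Therefore $d(y_{i-1},y_{i+1})\le\ell_{s_i}+\ell_{s_{i+1}}-4D$, which means that $(y_{i-1}|y_{i+1})_{y_i}\ge2D$. This contradicts Proposition~\ref{letters}(ii). The second statement follows because no point is both behind and beyond the same edge.
\end{proof}

\begin{lemma}\label{rigid}
Let $[h,w]$ and $[h',w']$ be paths with the same number $n\ge1$ of edges, and put $R=14D+2\bar\ell$.
\begin{enumerate}
\item[(i)] If they have the same initial vertex and some point is beyond the last edge of both, then $w=w'$ and their final vertices are at distance at most $R$.
\item[(ii)] If they have the same final vertex and some point is behind the first edge of both, then $w=w'$ and their initial vertices are at distance at most $R$.
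\end{enumerate}
\end{lemma}
\begin{proof}
Proposition~\ref{letters} is symmetric under reversal, so it suffices to prove (i). Let $x$ be the given point and let $c$ be a geodesic from the common initial vertex $y_0$ to $x$. By Lemma~\ref{order}, $y_0$ is behind and $x$ is beyond every edge of both paths.

Suppose that the first $j-1$ letters of $w$ and $w'$ agree. Then $r=d(y_0,y_{j-1})$ is the same for both paths. Let $t\in[6D,\ell-6D]$. Since $y_0$ is behind $e_j$, we have $d(y_0,y_j)\ge r+\ell_{s_j}-10D$. The triangle inequality gives
\[r+t-10D\le d(y_0,e_j(t))\le r+t.\]
By \eqref{crossing}, $e_j(t)$ is therefore within $D$ of a point $c(v)$ with $r+t-11D\le v\le r+t+D$. The same holds for the edge $e_j'$ of the second path. So $d(e_j(t),e_j'(t))\le14D$ for all such $t$, and the $j$th letters agree by Proposition~\ref{letters}(iii). By induction $w=w'$, and the estimate for $j=n$ bounds the distance between the final vertices by $R$.
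\end{proof}

Let $C\geq 1$ be the number of points of the orbit $Go$ at distance at most $R$ from $o$. It is finite because the action is proper and $K$ is open. Let $m_K$ be the Haar probability measure of $K$.

\begin{lemma}\label{probability}
For every nonempty word $w$ and every $x\in X$,
\begin{align*}
m_K\{k\in K: x\text{ is beyond the last edge of }[k,w]\}&\le C/\deg(w),\\
m_K\{k\in K: x\text{ is behind the first edge of }[kw^{-1},w]\}&\le C/\deg(w).
\end{align*}
\end{lemma}
\begin{proof}
The point $kwo$ is uniformly distributed on a set with $\deg(w)$ elements. By Lemma~\ref{rigid}(i), it takes at most $C$ values on the first set. For the second set, use the point $kw^{-1}o$, Lemma~\ref{rigid}(ii) and the equality $\deg(w^{-1})=\deg(w)$.
\end{proof}

\section{Existence of the principal factor}

For $g\in G_0$, we consider the normalized Hecke operator
\[x_g=\deg(g)^{1/2}\,p\lambda_gp\in L(G_0).\]
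The trivial bound $\norm{x_g}\le\deg(g)^{1/2}$ may be exponential in the length of $g$. For our words, a linear bound holds.

\begin{proposition}\label{haagerup}
There is a constant $C_0$ such that $\norm{x_g}\le C_0(n+1)$ for every word $g=s_1\cdots s_n$.
\end{proposition}
\begin{proof}
For $0\le j\le n$, let $E_j$ be the set of $t\in G$ such that $to$ is beyond exactly $j$ edges of $[1,g]$. These sets partition $G$. By Lemma~\ref{order}, if $t\in E_j$, then $to$ is beyond $e_j$ and behind $e_{j+2}$, whenever these edges exist. Put $g'=s_1\cdots s_j$ and $g''=s_{j+2}\cdots s_n$, where empty words have degree $1$.

Let $\xi,\eta\in L^2(G)$ be left $K$-invariant. If $k^{-1}t\in E_j$ and $g'$ is nonempty, then $to$ is beyond the last edge of $[k,g']$. Lemma~\ref{probability} gives
\[\int_{E_j}|\eta(t)|^2\,dt=\int_G|\eta(t)|^2\,m_K\{k:k^{-1}t\in E_j\}\,dt\le\frac C{\deg(g')}\norm\eta^2.\]
If $k^{-1}t\in g^{-1}E_j$ and $g''$ is nonempty, then $to$ is behind the first edge of $[k(g'')^{-1},g'']$. In the same way,
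\[\int_{E_j}|\xi(g^{-1}t)|^2\,dt=\int_{g^{-1}E_j}|\xi(t)|^2\,dt\le\frac C{\deg(g'')}\norm\xi^2.\]
Both bounds are trivial for empty words. With $d_0=\max(\deg(a),\deg(b))$, we have $\deg(g)\le d_0\deg(g')\deg(g'')$. Applying the Cauchy--Schwarz inequality on each $E_j$, we obtain
\[|\langle\lambda_g\xi,\eta\rangle|\le(n+1)\,C\,d_0^{1/2}\deg(g)^{-1/2}\norm\xi\norm\eta.\qedhere\]
\end{proof}

Fix $n\ge1$. For each of the $2^n$ words $w$ of length $n$, let $g_w$ be the word $waw$, and put
\[\Phi=\sum_wx_{g_w}Jx_{g_w}J\in B(L^2(G)),\qquad\widehat\Phi=\sum_wx_{g_w}\otimes Jx_{g_w}J\in B(L^2(G)\otimes L^2(G)).\]
Let $\Omega=\mu(K)^{-1/2}1_K$. We denote the essential norm by $\norm{\cdot}_{\mathrm{ess}}$.

\begin{proposition}\label{gap}
With $\beta_n=2^{n/2+1}C_0^2(2n+2)^2$, we have
\[\langle\Phi\Omega,\Omega\rangle=2^n,\qquad\norm{\widehat\Phi}\le\beta_n,\qquad\norm{\Phi}_{\mathrm{ess}}\le\beta_n.\]
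\end{proposition}
\begin{proof}
Write $\Phi_w=x_{g_w}Jx_{g_w}J$ and abbreviate $g=g_w$. Since $g\in G_0$, for bi-$K$-invariant $\xi,\eta$ we have
\begin{equation}\label{form}
\langle\Phi_w\xi,\eta\rangle=\deg(g)\int_G\xi(g^{-1}tg)\overline{\eta(t)}\,dt.
\end{equation}
In particular, $\langle\Phi_w\Omega,\Omega\rangle=\deg(g)\,\mu(K\cap gKg^{-1})/\mu(K)=1$. This proves the first formula.

Define the bi-$K$-invariant sets
\begin{align*}
A_w&=\{t\in G: to\text{ is beyond the last edge of }[k,w]\text{ for some }k\in K\},\\
B_w&=\{t\in G: to\text{ is behind the first edge of }[kw^{-1},w]\text{ for some }k\in K\}.
\end{align*}
By Lemma~\ref{rigid}, the sets $A_w$ are pairwise disjoint, and so are the sets $B_w$. Let $e_1,\dots,e_{2n+1}$ be the edges of $[1,g]$. If $t\notin A_w$, then $to$ is not beyond $e_n$. If $g^{-1}t'\notin B_w$, then $t'o$ is not behind $e_{n+2}$. So Lemma~\ref{order} shows that
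\begin{equation}\label{pingpong}
t\notin A_w\text{ and }g^{-1}t'\notin B_w\quad\Longrightarrow\quad to\text{ is behind }e_{n+1}\text{ and }t'o\text{ is beyond }e_{n+1}.
\end{equation}

The conclusion of \eqref{pingpong} is impossible for $t'=t$. Hence $(1-P_{A_w})x_g(1-P_{B_w})=0$, that is,
\[x_g=P_{A_w}x_g+(1-P_{A_w})x_gP_{B_w}.\]
If $(P_w)$ are pairwise orthogonal projections, then $\norm{\sum P_wS_w}$ and $\norm{\sum S_wP_w}$ are at most $(\sum\norm{S_w}^2)^{1/2}$ for all operators $S_w$. Together with Proposition~\ref{haagerup}, this gives $\norm{\widehat\Phi}\le\beta_n$.

Now take $t'=tg$ in \eqref{pingpong}. If $t\notin A_w$ and $g^{-1}tg\notin B_w$, then by \eqref{crossing} a geodesic from $to$ to $tgo$ passes within $D$ of $e_{n+1}$. This geodesic has length at most $(2n+1)\bar\ell$, so $t$ belongs to the compact bi-$K$-invariant set
\[F=\{t\in G:d(o,to)\le(4n+2)\bar\ell+D\}.\]
By \eqref{form}, it follows that $(1-P_F)(1-P_{A_w})\Phi_w(1-P_{B_w})=0$. Therefore
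\[(1-P_F)\Phi=(1-P_F)\sum_w\big(P_{A_w}\Phi_w+(1-P_{A_w})\Phi_wP_{B_w}\big),\]
and this operator has norm at most $\beta_n$, as before. Finally, $P_F\Phi=P_F\Pi\Phi$ has finite rank, because $F$ is a finite union of double cosets.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $n$ such that $\beta_n+1<2^n$. Let $(h_i)_{i\ge1}$ be a sequence in $G_0$ meeting every double coset in $K\backslash G_0/K$, and put
\[y=\sum_{i\ge1}2^{-i-1}p(\lambda_{h_i}+\lambda_{h_i}^*)p,\qquad T=\tfrac12(\Phi+\Phi^*)+yJpJ,\qquad\widehat T=\tfrac12(\widehat\Phi+\widehat\Phi^*)+y\otimes JpJ.\]
The operator $T$ is self-adjoint, satisfies $T=\Pi T\Pi$, and lies in the algebra generated by $L(G_0)$ and $JL(G_0)J$. Since $\norm y\le1$ and $\langle y\Omega,\Omega\rangle\ge0$, Proposition~\ref{gap} yields
\begin{equation}\label{T}
\max\big(\norm T_{\mathrm{ess}},\norm{\widehat T}\big)<2^n\le\langle T\Omega,\Omega\rangle.
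\end{equation}

\medskip\noindent\textbf{Step 1. A simple eigenvalue.}
The space $\mathcal H_0=\Pi L^2(G_0)$ is invariant under $T$ and contains $\Omega$. It has an orthonormal basis of normalized indicator functions of double cosets. In this basis, $\Phi$ has nonnegative entries by \eqref{form}. All entries of $y$ are strictly positive: given double cosets $D_1,D_2\subseteq G_0$, some $h\in G_0$ has $\mu(hD_1\cap D_2)>0$, and $p\lambda_hp$ only depends on $KhK$. So all entries of $T$ on $\mathcal H_0$ are strictly positive.

Let $r$ be the maximum of the spectrum of $T|_{\mathcal H_0}$. By \eqref{T}, we have $r\ge2^n>\norm T_{\mathrm{ess}}$, so $r$ is an eigenvalue. If $\xi=\xi^+-\xi^-$ is a real eigenvector for $r$, then
\[4\langle T\xi^+,\xi^-\rangle=\langle T|\xi|,|\xi|\rangle-\langle T\xi,\xi\rangle\le0.\]
Hence $\xi^+=0$ or $\xi^-=0$, and the equation $r\xi=T\xi$ shows that $\xi$ vanishes nowhere on $G_0$. Two such eigenvectors cannot be orthogonal. So the eigenspace of $r$ in $\mathcal H_0$ is spanned by a single nonnegative function $\xi$.

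\medskip\noindent\textbf{Step 2. The principal projection.}
The center $\mathcal Z_0$ of $L(G_0)$ preserves $\mathcal H_0$ and commutes with $T$. It therefore acts on $\xi$ by a normal character. The support of this character is a minimal projection $z\in\mathcal Z_0$ with $z\xi=\xi$.

Let $g\in G$. Then $\lambda_gz\lambda_g^*$ is also a minimal projection of $\mathcal Z_0$, and it fixes the nonnegative function $\lambda_g\rho_g\xi\in L^2(G_0)$. By Lemma~\ref{positive}, applied to $G_0$, we get $\lambda_gz\lambda_g^*=z$. Thus $z$ is central in $L(G)$.

Put $M=zL(G)$, and let $\varphi$ be the restriction of the Plancherel weight to $M$. The centralizer of $\varphi$ is the factor $zL(G_0)$. It contains the center of $M$, so $M$ is a factor. Since $z\xi=\xi$, the projection $z$ is principal and $M=M(G)$.

\medskip\noindent\textbf{Step 3. Fullness and nonamenability.}
Since $r>\norm T_{\mathrm{ess}}$, the point $r$ is isolated in the spectrum of $T$ on $L^2(G)$. Its spectral projection $e$ has finite rank and belongs to $C^*(T)$. Then $ze$ is a compact operator in $C^*(M,JMJ)$, acting on $zL^2(G)$, and it is nonzero because $ze\xi=\xi$. By Lemma~\ref{full}, $M$ is full.

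If $M$ were amenable, the product map $M\odot JMJ\to B(zL^2(G))$ would be contractive for the minimal tensor norm \cite{Co76}. This would give $r\le\norm{zT}\le\norm{\widehat T}$, contradicting \eqref{T}.

\medskip\noindent\textbf{Step 4. The type.}
The operator $\Delta_\varphi$ is multiplication by $\delta_G$ on $zL^2(G)$. For every $g\in G$, the vector $\lambda_g\xi$ lies in $zL^2(G)$ and is supported on $gG_0$. So the point spectrum of $\Delta_\varphi$ is exactly $\delta_G(G)$. As $M$ is full and the centralizer of $\varphi$ is a factor, we get $\Sd(M)=\delta_G(G)$, and $S(M)$ is the closure of $\delta_G(G)$ in $[0,\infty)$. This determines the type when $G$ is not unimodular. If $G$ is unimodular, then $\varphi$ is a trace and the nonamenable factor $M$ is of type II.
\end{proof}

\section{Hyperbolic groups, buildings and unique prime factorization}

We need the following results from \cite[Sections~5 and~8 and Theorem~D]{CCMT15}. Let $G$ be a nonamenable hyperbolic group.
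\begin{enumerate}
\item[(H1)] The action of $G$ on its boundary is non-elementary, and $G$ has a largest compact normal subgroup $W$. The quotient $G/W$ is either a virtually connected simple Lie group of rank one or totally disconnected.
\item[(H2)] The group $G$ has a cocompact amenable subgroup if and only if it is $2$-transitive on its boundary. In that case, $G/W$ is either a virtually connected simple Lie group of rank one, or a closed group of automorphisms of a locally finite tree that is $2$-transitive on the set of ends.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{hyperbolic}]
The group $G$ is nonamenable. A virtually connected Lie group has a cocompact amenable subgroup, so $G/W$ is totally disconnected by (H1). Hence $G$ acts properly and cocompactly on a Cayley--Abels graph $X$ of $G/W$. This is a connected hyperbolic graph of bounded degree, and the vertex stabilizers are open. The action is non-elementary with limit set $\partial X$, and in particular $G$ contains loxodromic elements. By (H2), it is not $2$-transitive on $\partial X$. Theorem~\ref{main} now gives all assertions except solidity. Because of its action on $X$, the group $G$ belongs to class $\mathcal S$ by \cite[Section~7]{BDV18}. So $L(G)$ is solid by \cite{BDV18}, and so is its direct summand $M(G)$.
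\end{proof}

\begin{proof}[Proof of Corollary~\ref{characterization}]
If $G$ has no cocompact amenable subgroup, then $L(G)$ is nonamenable by Theorem~\ref{hyperbolic}. Conversely, suppose that $G$ has such a subgroup. If $G$ is amenable, so is $L(G)$. Otherwise (H2) applies with $W$ trivial. Then $L(G)$ is amenable by \cite[Corollary~6.9]{Co76} in the Lie case, and by \cite[Theorem~B]{HM26}, applied to the minimal invariant subtree, in the tree case.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{buildings}]
The Davis realization $X$ of the building is a proper CAT(0) space on which $G$ acts properly, with open stabilizers. In the proof of \cite[Theorem~1.1]{CF10}, Caprace and Fujiwara show that $G$ contains two rank one isometries that are independent and inequivalent. Independence means that their fixed point sets in $\partial X$ are disjoint, so the action is non-elementary. Inequivalence implies that no element of $G$ maps an oriented axis of one to a line parallel to an oriented axis of the other. So their ordered pairs of fixed points lie in different $G$-orbits, and Theorem~\ref{main} applies. Being chamber-transitive, $G$ is generated by the compact stabilizers of the panels of one chamber. It is therefore unimodular.
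\end{proof}

For the last proof, recall the class $\mathcal C_{(\mathrm{AO})}$ of \cite{HI17}. It contains the von Neumann algebras with separable predual that satisfy the strong condition (AO). It is stable under passing to possibly non-unital subalgebras with expectation, and in particular to direct summands. We use the following two results.
\begin{enumerate}
\item[(U1)] If $G$ belongs to class $\mathcal S$, then $L(G)$ satisfies the strong condition (AO) \cite[Section~6]{De19}.
\item[(U2)] Let $M_1,\dots,M_n$ and $N_1,\dots,N_k$ be nonamenable factors in $\mathcal C_{(\mathrm{AO})}$ whose tensor products are stably isomorphic. Then $n=k$ and, after relabeling, $M_i$ is stably isomorphic to $N_i$ for all $i$ \cite[Theorems~A and~B]{HI17}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{upf}]
As in the proof of Theorem~\ref{hyperbolic}, all groups involved belong to class $\mathcal S$ and have compact open subgroups. By (U1), all direct summands of the $L(G_i)$ and the $L(H_j)$ belong to $\mathcal C_{(\mathrm{AO})}$.

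The factor $M=M(G_1)\ovt\cdots\ovt M(G_n)$ is a direct summand of $L(G_1\times\dots\times G_n)$. By Step~3 of the proof of Theorem~\ref{main}, each $C^*(M(G_i),JM(G_i)J)$ contains the compact operators. So $M$ is full by Lemma~\ref{full}.

By assumption, $M$ is stably isomorphic to a factor summand of $L(H_1)\ovt\cdots\ovt L(H_m)$. A minimal central projection of a tensor product is a tensor product of minimal central projections. This summand therefore has the form $N_1\ovt\cdots\ovt N_m$, where $N_j$ is a factor summand of $L(H_j)$. Each $N_j$ is full, and an amenable full factor is of type I. So $M$ is stably isomorphic to the tensor product of those $N_j$ that are nonamenable. By (U2), there are exactly $n$ of them. Hence $n\le m$, and $n=m$ by symmetry. Again by (U2), there is a permutation $\sigma$ such that $M(G_i)$ is stably isomorphic to $N_{\sigma(i)}$. This proves (i).

The Plancherel weight of $H_j$ restricts to an almost periodic weight on $N_j$ with point spectrum contained in $\delta_{H_j}(H_j)$. Since $\Sd$ is invariant under stable isomorphism, Theorem~\ref{hyperbolic} gives
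\[\delta_{G_i}(G_i)=\Sd(M(G_i))=\Sd(N_{\sigma(i)})\subseteq\delta_{H_{\sigma(i)}}(H_{\sigma(i)}).\]
By symmetry, there is a permutation $\tau$ with $\delta_{H_j}(H_j)\subseteq\delta_{G_{\tau(j)}}(G_{\tau(j)})$ for all $j$. Following these inclusions around the cycles of $\tau\sigma$, we see that all of them are equalities. This proves (ii), for the same relabeling $\sigma$.
\end{proof}

\end{document}
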